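\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bs}{\backslash}
\newcommand{\om}{\omega}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Aut}{Aut}

\title{Elliptic and K3 surfaces dominated by ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

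\begin{abstract}
This paper proves that a smooth projective surface of Kodaira dimension at most one is rationally dominated by a finite volume ball quotient if and only if it is birational to a surface defined over $\Qb$. The finite index subgroups of one Deligne--Mostow lattice in $\PU(2,1)$ suffice. In particular, every K3 surface and every elliptic fibration over $\Qb$ is dominated by a ball quotient, with no deformation allowed. This answers Farb's question of which elliptic fibrations are so dominated. The rational form of Gromov's question, which does allow deformation, is answered for all surfaces not of general type, and there the ball quotient can be taken compact and arithmetic.
\end{abstract}

\section{Introduction}\label{sec:Intro}

A \emph{ball quotient} will mean the quasiprojective variety $\Lambda \bs \bbB^n$ attached to a lattice $\Lambda < \PU(n,1)$, not necessarily cocompact. One variety \emph{dominates} another if it admits a dominant rational map to it. Every curve is dominated by a quotient of the disk, and Belyi's theorem \cite{Belyi} says that finite index subgroups of the modular group account for exactly the curves defined over $\Qb$. Far less is known for surfaces. Holzapfel proposed as a working hypothesis that ball quotients are ubiquitous among them \cite{Holzapfel, KK}, and the following two questions are recorded in \cite[Qtns.\ 1.1, 1.7]{Stover}.

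\begin{qtn}[Gromov]\label{qtn:Gromov}
Can every algebraic variety be deformed to one that receives a dominant regular map, or at least a dominant rational map, from a ball quotient?
\end{qtn}

\begin{qtn}[Farb]\label{qtn:Farb}
For which elliptic fibrations is there a dominating ball quotient?
\end{qtn}

Stover \cite{Stover} treated the rational form of Question \ref{qtn:Gromov} for surfaces of Kodaira dimension $\kappa \le 0$ by exhibiting a special member of each deformation class. For $\kappa = 1$ the examples listed there are products and the surfaces of Livn\'e \cite{Livne}, and Shioda's modular surfaces \cite{Shioda} are singled out as a test case. The main result of this paper determines all surfaces with $\kappa \le 1$ that are dominated by a ball quotient.

\begin{thm}\label{thm:Main}
Let $\Gamma < \PU(2,1)$ be the Deligne--Mostow lattice with weights $(3,3,5,6,7)/12$. For a smooth complex projective surface $V$ with $\kappa(V) \le 1$, the following are equivalent:
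\begin{enumerate}
\item $V$ is dominated by $\Lambda \bs \bbB^2$ for a finite index subgroup $\Lambda$ of $\Gamma$;
\item $V$ is dominated by a ball quotient of some dimension;
\item $V$ is birational to a surface defined over $\Qb$.
\end{enumerate}
\end{thm}

One can of course take $\Lambda$ torsion-free. Every elliptic fibration has $\kappa \le 1$, so this answers Question \ref{qtn:Farb}. No section is assumed, and there is no restriction on the singular or multiple fibers.

\begin{cor}
Every elliptic modular surface is dominated by a ball quotient. A projective K3 surface is dominated by a ball quotient if and only if it is defined over $\Qb$.
\end{cor}

Any projective surface deforms to one defined over $\Qb$, so Theorem \ref{thm:Main} also settles the rational form of Question \ref{qtn:Gromov} when $\kappa \le 1$. The lattice $\Gamma$ is neither cocompact nor arithmetic. If deformation is allowed, both properties can be recovered.

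\begin{thm}\label{thm:Compact}
Every smooth projective surface with $\kappa \le 1$ is deformation equivalent to a projective surface dominated by a compact arithmetic quotient of $\bbB^2$.
\end{thm}

The heart of Theorem \ref{thm:Main} is the case of an elliptic fibration with nonconstant $j$-map. The difficulty is that the orbifold weights on $\Gamma \bs \bbB^2$ are bounded, while $j$ can have poles and critical points of any order. The argument manipulates pairs of automorphic functions with prescribed orders of vanishing, introduced in \S\ref{sec:Pairs}, and has three steps.

The first, in \S\ref{sec:Belyi}, is a version of Belyi's theorem in which all ramification indices divide $6$. Bogomolov and Tschinkel asked whether the indices in Belyi's theorem can be bounded \cite{BT}. The recent preprint \cite{Bounded} answers this, with a bound of six over $\Qb$, and no priority for boundedness is claimed here. What is needed below is divisibility, along with control of an auxiliary point in the spirit of \cite{Mochizuki}, so a complete proof is included.

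The other two steps are specific to dimension two. In \S\ref{sec:Smooth}, the curve $g(x_2) = e^{2\pi i/3} g(x_1)$ for a suitable rational function $g$ creates ramification of any order along smooth fibers. This deals with the critical points of $j$. The poles are handled in \S\ref{sec:Elliptic} by genus two covers of a fixed elliptic curve. As studied by Frey and Kani \cite{FK, Kani}, such a cover of degree $n$ has a second elliptic quotient with full level $n$ structure, although its own ramification is bounded independently of $n$. Theorems \ref{thm:Main} and \ref{thm:Compact} are then proved in \S\ref{sec:Cleanup} and \S\ref{sec:Compact}.

Question \ref{qtn:Gromov} is not resolved here for surfaces of general type, and the maps constructed are only rational. The following is also left open.

\begin{qtn}
Does Theorem \ref{thm:Main} hold with a cocompact lattice in place of $\Gamma$?
\end{qtn}

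\section{Adapted pairs}\label{sec:Pairs}

Place the points of weights $5/12$, $7/12$, $6/12$ at $0, 1, \infty$, and let $x, y$ be the positions of the two points of weight $3/12$. By \cite{DM} (see also \cite[Thm.\ 4.1]{KLW}), $\Gamma \bs \bbB^2$ is the space of stable configurations, and the quotient map from $\bbB^2$ branches to order $(1 - \mu_i - \mu_j)^{-1}$ where points with $\mu_i + \mu_j < 1$ collide. Thus $\Gamma \bs \bbB^2$ is the blowup of $\bbP^1 \times \bbP^1$ at $(1,1)$ with the point $(\infty, \infty)$ removed, and its branch curves are as follows.
\begin{equation}\label{eq:Weights}
\begin{array}{c|c|c|c|c|c}
\text{curve} & x \text{ or } y = 0 & x \text{ or } y = 1 & x \text{ or } y = \infty & x = y & \text{exceptional} \\ \hline
\text{order} & 3 & 6 & 4 & 2 & 12
\end{array}
\end{equation}

Let $\calF$ be the field of meromorphic functions on $\bbB^2$ that are algebraic over $\bbC(x,y)$. Each has finite $\Gamma$-orbit, so it is a rational function on some $\Lambda \bs \bbB^2$ with $\Lambda$ of finite index. Condition (1) of Theorem \ref{thm:Main} therefore says that $\bbC(V)$ embeds in $\calF$.

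An irreducible analytic curve $D \subset \bbB^2$ defines a valuation $\nu$ on $\calF$. For distinct $\calF$-points $a, b$ of a smooth projective curve $C$, let $(a \cdot b)$ be the multiplicity of $D$ in the pullback of the diagonal of $C \times C$. It is positive exactly when $a$ and $b$ have the same \emph{reduction}, meaning restriction to $D$. On $\bbP^1$,
\[
(a \cdot b) = \nu(a - b) + (a \cdot \infty) + (b \cdot \infty).
\]
Divisibility statements about $\nu$ or $(a \cdot b)$ are always meant for every $D$.

\begin{lem}\label{lem:Lift}
Let $W' \to W$ be a finite \'etale cover of smooth varieties and $a \in W(\calF)$. Suppose that, for each $D$, the image under $a$ of a small loop around a general point of $D$ has trivial monodromy. Then all points of $W'$ over $a$ are defined over $\calF$.
\end{lem}

\begin{proof}
Away from an analytic subset of $\bbB^2$, $a$ is a holomorphic map to $W$. Since the ball is simply connected, the loops in question normally generate the fundamental group of the complement. Every lift is thus single-valued, and it is meromorphic because its coordinates are algebraic over $\calF$.
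\end{proof}

In particular, a nonconstant $a \in C(\calF)$ lifts to a branched cover of $C$ if each ramification index over each $c \in C(\bbC)$ divides $(a \cdot c)$.

A \emph{weighting} of $C$ is a function $w : C(\bbC) \to \bbZ_{>0}$ equal to $1$ outside a finite set of \emph{weighted points}. Write $6_A$ for the weighting equal to $6$ on $A$ and $1$ elsewhere. A finite map $f : (C', w') \to (C, w)$ is \emph{admissible} if $e_f(c')\, w'(c')$ divides $w(f(c'))$ for all $c'$, where $e_f$ is the ramification index. Compositions of admissible maps are admissible. A pair of algebraically independent points $x, y \in C(\calF)$ is \emph{adapted} to $w$ if:
\begin{itemize}
\item[(A1)] $w(c)$ divides $(x \cdot c)$ and $(y \cdot c)$ for all $c$;
\item[(A2)] $2w(c)$ divides $\min\{(x \cdot c), (y \cdot c)\}$ for all weighted $c$;
\item[(A3)] $(x \cdot y)$ is even.
\end{itemize}

\begin{lem}\label{lem:Pullback}
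Suppose $f : (C', w') \to (C, w)$ is admissible and $(x,y)$ is adapted to $w$. Then any lifts $x', y'$ of $x, y$ lie in $C'(\calF)$ and form a pair adapted to $w'$. Moreover, $(x' \cdot c')$ is either $0$ or $(x \cdot f(c'))/e_f(c')$.
\end{lem}

\begin{proof}
The lifts exist by Lemma \ref{lem:Lift} and (A1). The last assertion is clear in local coordinates, and it gives (A1) and (A2) for $w'$. For (A3), suppose that $x'$ and $y'$ have the same reduction. If it is not a ramification point, then $(x' \cdot y') = (x \cdot y)$. Otherwise choose coordinates with $x = (x')^e$ and $y = (y')^e$. Then $m = \min\{\nu(x'), \nu(y')\}$ is even by (A2). All but at most one of the factors of $x - y = \prod_{\zeta^e = 1}(x' - \zeta y')$ have valuation $m$, so $\nu(x' - y')$ is $m$ or $\nu(x-y) - (e-1)m$. Both are even.
\end{proof}

Let $w_0$ be the weighting of $\bbP^1$ with weights $3, 6, 6$ at $0, -1, \infty$.

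\begin{lem}\label{lem:Start}
There is a pair adapted to $w_0$.
\end{lem}

\begin{proof}
By \eqref{eq:Weights}, the coordinates $(x,y)$ are adapted to the weights $3, 6, 4$ at $0, 1, \infty$. The polynomial $f = 4t^3 - 3t^4$ satisfies $1 - f = (t-1)^2(3t^2 + 2t + 1)$. It is therefore admissible when its source has weight $3$ at $1$ and weight $6$ at the roots of $3t^2 + 2t + 1$. Apply Lemma \ref{lem:Pullback} and change coordinates.
\end{proof}

\section{Belyi maps with ramification dividing six}\label{sec:Belyi}

This section concerns curves only, and its goal is the following result.

\begin{thm}\label{thm:Belyi}
Let $A, S, \Phi \subset \bbP^1(\Qb)$ be finite, with $S$ nonempty and disjoint from $A$. There is an admissible map $\beta : (\bbP^1, 6_A) \to (\bbP^1, w_0)$ over $\Qb$ such that $\beta(S)$ is a single point not in $\Phi \cup \{0, -1, \infty\}$.
\end{thm}

Set $\om = e^{2\pi i/3}$ and $k = \bbQ(\om)$. A \emph{configuration} is a weighting of $\bbP^1$ with algebraic weighted points and weights dividing $6$, together with one unweighted \emph{marked point}. A \emph{move} is an admissible map between configurations that respects marked points. For instance, raising weights to $6$ is a move.

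Let $E$ be the elliptic curve $Y^2 = X^3 + 1$, where $\om$ acts by $X \mapsto \om X$. The function $\pi = X^3$ is the quotient by the sixth roots of unity, and it ramifies to orders $3, 2, 6$ over $0, -1, \infty$. Points of $E(\Qb)$ are \emph{independent} if they are linearly independent over $\bbZ[\om]$. A configuration is \emph{standard of rank $r$} if it has weight $6$ at $0, -1, \infty, x_1, \dots, x_r$ and marked point $x_0$, where all $x_i = \pi(P_i)$ lie in $k$ and $P_0, \dots, P_r$ are independent.

For $m \equiv 1 \pmod 6$, multiplication by $m$ descends to a map $L_m$ of $\bbP^1$ that fixes $0, -1, \infty$ and is unramified at those points. It is a move between standard configurations. By independence, the tuples $(L_m(x_i))_i$ are Zariski dense in $(\bbP^1)^{r+1}$ as $m$ runs over any arithmetic progression.

\begin{lem}\label{lem:Descent}
There is an admissible map from $(\bbP^1, 6_A)$ to a standard configuration of positive rank that sends $S$ to the marked point.
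\end{lem}

\begin{proof}
Fix a squarefree binary form $P$ of large degree that vanishes on $S$ and nowhere on $A$. Let $Q$ be a general form of the same degree vanishing on $A$. The Jacobians of the pairs $(P,Q)$ form a linear system without base points. By Bertini's theorem, $P/Q$ has only simple ramification and is unramified on $A$. It therefore maps admissibly to a configuration with marked point $0$.

Next comes a variant of Belyi's first reduction. Enlarge the weighted set to be Galois stable over $k$, and let $P$ now be the form over $k$ that cuts out its $d \ge 2$ irrational points. As $Q$ runs over all forms of degree $d$, the Jacobians of $(P,Q)$ form a linear system without base points of degree $2d-2$ and dimension $d-1$. Its members through $d-1$ general $k$-rational points are Zariski dense.

Choose $Q$ over $k$ giving a general such member. Then $P/Q$ has simple ramification and is unramified at the weighted points. Its fiber through the marked point $s$ is defined by $P(s)Q - Q(s)P$, a general form vanishing at $s$, so this fiber is reduced and has no weighted point. Thus $P/Q$ is a move, and it leaves at most $d-1$ irrational weighted points. By induction the marked point $x_0$ and the weighted points $x_1, \dots, x_r$ can be taken in $k$, with $r \ge 1$.

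Rescale so that no $x_i - x_j$ equals $1$. Choose distinct large primes $\mathfrak p_i$ of $k$, and translate so that $x_i$ has valuation one at $\mathfrak p_i$ for every $i$. Then $x_j$ for $j \ne i$ and all $x_j + 1$ are units at $\mathfrak p_i$. Hence an inertia element at $\mathfrak p_i$ multiplies $P_i$ by $\om$ and fixes the other $P_j$. A relation $\sum a_j P_j = 0$ therefore gives $(\om - 1) a_i P_i = 0$. There are only finitely many torsion points of degree at most $6$ over $k$, so $P_i$ has infinite order when $\mathfrak p_i$ is large. The $P_i$ are thus independent, and it remains only to give $0, -1, \infty$ weight $6$.
\end{proof}

Independence will be maintained by a form of N\'eron's specialization argument. It rests on the following Hilbert irreducibility theorem \cite[Thm.\ 1.4]{CDJLZ}. \emph{Let $B$ be an abelian variety over a number field $K$, $\Omega < B(K)$ a Zariski dense subgroup, and $W \to B$ a finite surjective map from a normal integral variety with no nontrivial \'etale subcover. Then the fibers over some finite index coset in $\Omega$ are integral.}

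\begin{lem}\label{lem:Neron}
Let $P \in E^n(\Qb)$ have independent coordinates, and let $W \to E^n$ be a finite Galois cover over $\Qb$ with $W$ normal and irreducible. Let $\sigma_1, \dots, \sigma_d : W \dashrightarrow E$ be maps with no nontrivial $\bbZ[\om]$-linear combination constant. Suppose the Galois group multiplies each $\sigma_i$ by a character $\chi_i$ that is nontrivial on the inertia group of some divisor. Then every arithmetic progression has a subprogression on which the values of the $\sigma_i$ at a point over $mP$ are independent, provided that $mP$ avoids a fixed proper closed subset.
\end{lem}

\begin{proof}
The map $(\sigma_i)$ carries the first homology of a smooth open subset of $W$ onto a finite index subgroup of $H_1(E^d, \bbZ)$. Take a prime $\ell \ge 5$ not dividing the index. Adjoining points $Q_i$ with $\ell Q_i = \sigma_i$ gives a cover $W' \to W$ with group $\Delta = E[\ell]^d$, and $W' \to E^n$ is Galois. Let $I$ be the normal subgroup generated by the inertia groups of divisors. It acts on the $i^{th}$ factor of $\Delta$ through a nontrivial group of sixth roots of unity. Thus $[I, \Delta] = \Delta$, and so $\Delta \le [I,I]$.

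By purity, $B = W'/I$ is \'etale over $E^n$, hence is an abelian variety, and $W' \to B$ has no nontrivial \'etale subcover. Lift $P$ to $P' \in B$ and work over a number field $K \supset k$ where all this is defined. Given a progression $m_0 + M\bbZ$, apply the theorem above to $\Omega = \langle MP' \rangle$ after translating by $m_0 P'$. On a subprogression, the fiber over $mP'$ then has Galois group $I$ whenever it is \'etale.

If the values of the $\sigma_i$ there were dependent, some $\sum a_i Q_i$ with not all $a_i$ divisible by $\ell$ would be torsion. Torsion points of $E$ are defined over abelian extensions of $K$, so this point would be fixed by $[I,I]$. But $\Delta$ does not fix it.
\end{proof}

Two elementary moves are used repeatedly. The M\"obius transformation $u(t) = (t + \om)/(t + \om^2)$ sends $0, 1, \infty$ to the cube roots of unity. So $u^3$ merges these three points without ramifying at them, and it creates two points of weight $3$.

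Second, take the double cover branched over four points, with origin over a chosen one. Multiplication by $2$ descends to the \emph{Klein move}, which is unramified at the four points and sends them all to the chosen one. Its target has weight $6$ at the chosen point and weight $2$ at the other three. Under either move, further points in general position keep their weights.

\begin{lem}\label{lem:Round}
A standard configuration of rank $r \ge 2$ can be moved to one of rank $r - 1$.
\end{lem}

\begin{proof}
\emph{Preparation.} The moves in this step are defined over $k$ and are valid for $(x_0, \dots, x_r)$ outside a proper closed subset. First merge $0, -1, \infty$ using $u^3$ in a suitable coordinate. Let the \emph{core} consist of the merged point, one of the new points of weight $3$, and the images of $x_1, x_2$. Outside the core lie the marked point $p_0$, the other point $p_1$ of weight $3$, and points $p_2, \dots, p_{r-1}$ of weight $6$. Now make the following moves, which depend only on the core.
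\begin{enumerate}
\item Put three core points at $0, 1, \infty$ and apply $u^3$. The core becomes $\{0, 1, \infty, c\}$ with $c$ a cube in $k$.
\item Apply the Klein move with origin $c$, so that $0, 1, \infty$ have weight $2$.
\item Apply $(u^3 - 1)/(u^3 + 1)$. This gives weights $2, 3, 3, 6$ at $0, 1, -1, z$, where $z$ is the image of $c$.
\item Apply $t^3$. This gives weight $6$ at $0, z^3$ and weight $3$ at $\infty, \pm 1$.
\item Apply $2t/(1 + t^2)$ and then $(t - z^3)/(1 - z^3 t)$. The core becomes $\{\pm 1, \pm z^3\}$, all of weight $6$.
\end{enumerate}
Let $\xi_j$ be the final image of $p_j$. The $r+1$ functions $z, \xi_j$ of the $x_i$ are algebraically independent. One may optionally finish with $\xi \mapsto z^3/\xi$, which preserves the core.

Let $v$ be the valuation of $k$ at $\sqrt{-3}$. A cube congruent to $-1$ modulo $\sqrt{-3}$ is congruent to $-1$ modulo $3$, and it follows that $v(c + \om) = v(c + \om^2)$. Thus $u(c)^3 \equiv \pm 1 \pmod{\sqrt{-3}}$, and so $v(z) \ne 0$. Using the optional move if necessary, one can therefore arrange that
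\begin{equation}\label{eq:Parity}
v(\xi_1) \ne 2 v(z).
\end{equation}

\emph{A curve with two maps to $E$.} Let $C_z$ be the cyclic cover of degree $6$ of the $\xi$-line given by
\[
X^3 = \frac{\xi^2 - 1}{z^6 - \xi^2}, \qquad Y^2 = \frac{z^6 - 1}{z^6 - \xi^2}.
\]
It ramifies only over $\pm z^3$ and $\pm 1$, to orders $6$ and $3$, so it has genus $4$. Both $\sigma^- = (X, Y)$ and $\sigma^+ = (z^2 X, \xi Y)$ are equivariant maps $C_z \to E$. They pull the invariant differential back to $dX/Y$ and $(z^2/\xi)\, dX/Y$, and the divisor of $dX/Y$ is the fiber over $\xi = 0$.

Regard the $2r$ points $\sigma^\pm(\xi_j)$ as maps to $E$ from the Galois cover of $E^{r+1}$ on which they become single-valued. Differentiating in $\xi_j$ shows that no nontrivial combination is constant.

To check the inertia hypothesis of Lemma \ref{lem:Neron}, consider the divisor on which moves (1)--(3) send $p_j$ to $\om z$. Since $\om z$ is not one of $0, \pm 1, z$, those moves are unramified at $p_j$, and $p_j$ is not in the core. The map from $E^{r+1}$ to the space of configurations is \'etale where the points are distinct, so $\xi_j - z^3$ vanishes simply along this divisor. Then $X^3$ has a simple pole there, or a simple zero if the optional move is used. This is the required ramification.

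Apply Lemma \ref{lem:Neron} twice, with and without the optional move. After a preliminary move $L_m$, one may then assume that the preparation is valid, that \eqref{eq:Parity} holds, and that the points $\sigma^\pm(\xi_j)$ are independent.

\emph{The reduction.} Write $\xi_1/z^2 = -b/a$ with $a, b \in \bbZ[\om]$ coprime, and set $\sigma = a\sigma^- + b\sigma^+$. Its differential is $(a + bz^2/\xi)\, dX/Y$, so $\sigma$ is simply ramified over $\xi_1$ and \'etale elsewhere. By equivariance, $\pi \circ \sigma$ descends to a function $h \in k(\xi)$.

Now compare ramification indices. The function $h$ has simple poles at $\pm z^3$. Over $\xi = \pm 1$ one has $\sigma = (a \pm b)T$ with $T = (0, \pm 1)$ a nonzero $\sqrt{-3}$-torsion point. By \eqref{eq:Parity}, exactly one of $a, b$ is divisible by $\sqrt{-3}$. Hence $\sigma = \pm T$ there, and $h$ has simple zeros at $\pm 1$. The points $\sigma(\xi_j)$ are independent, so $h$ has index $2$ at $\xi_1$, which has weight $3$, and index $1$ at the other $\xi_j$. All remaining ramification lies over $0, -1, \infty$ with indices $3, 2, 6$. Thus $h$ is a move to the standard configuration formed by $h(\xi_0), \dots, h(\xi_{r-1})$.
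\end{proof}

Removing the last point requires a congruence at $2$. For $\mu^3 \ne 1$, put
\[
R_\mu(\tau) = (1 + 3\mu\tau)^2 + 4(\mu^3 - 1)\tau^3, \qquad \tau = \frac{1}{t - \mu},
\]
and let $E_\mu$ be the elliptic curve $s^2 = R_\mu(\tau)$, viewed as a double cover of the $t$-line.

\begin{lem}\label{lem:Steer}
A standard configuration of rank one can be moved to a configuration with weight $3$ at $1, \om, \om^2$ and weight $6$ at some $\mu \in k$, where $\mu \equiv 0 \pmod 2$ and the marked point lifts to a point of infinite order on $E_\mu$.
\end{lem}

\begin{proof}
Let $v$ now be the valuation at the inert prime $2$, and write $a \sim b$ if $a/b \equiv 1 \pmod 2$. Change sign so that the weighted points are $0, 1, \infty, x$. The following maps are admissible for the indicated weights at $(0, 1, \infty)$. The last column holds for $v(t) \ge 1$, except that the last row needs $v(t) \ge 2$.
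\[
\begin{array}{l|c|l}
Z = 1 - u^3 = 3\sqrt{-3}\, t(1-t)/(t + \om^2)^3 & (6,6,6) \to (6,3,3) & Z(t) \sim t \\
F = 4t/(1+t)^2 & (6,3,3) \to (6,6,2) & F(t) \sim 4t \\
G = 1 - (1 + (\om - 1)t)^3 & (6,6,2) \to (6,3,6) & G(t) \sim \om^2 t \\
U = 27t/(t+2)^3 & (6,3,3) \to (6,6,3) & U(t) \sim t/8
\end{array}
\]
After a move $L_m$, assume that $x \ne -\om^{\pm 1}$. If $x \equiv \om^{\pm 1} \pmod 2$, then $Z(x)$ reduces to $1$ or $\infty$. So, after possibly applying $Z$ and permuting $0, 1, \infty$, one has $v(x) > 0$. The moves $FZ$, $GFZ$, $UZ$ multiply the class of $x$ by $4$, $4\om^2$, $1/8$. Use $GFZ$ if $x \sim 2^{v(x)}$, then $FZ$ until $v(x) \equiv 1 \pmod 3$, and then $UZ$ until $v(x) = 1$. The result is $x \sim 2\om^{\pm 1}$.

The Klein move with origin $0$, followed by $Z$, gives weights $6, 3, 3, 2$ at $0, 1, \infty, p$ with $p \sim 2\om^{\pm 1}$. Now apply $t \mapsto L(p/(2t))$, where
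\[
L(t) = \frac{t(t-2)^3}{(1-2t)^3} = 1 + \frac{(t-1)(t+1)^3}{(1-2t)^3}.
\]
This gives weight $6$ at $\infty$ and weight $3$ at $0$, $1$, and $L(p/2) \equiv \om^{\pm 1} \pmod 2$. These four points are distinct modulo $2$. A M\"obius transformation taking the last three to the cube roots of unity thus takes the first to a point $\mu$ that reduces to $0$ or $\infty$. Inverting if necessary gives $v(\mu) > 0$.

Fix this sequence of moves. Then $\mu$ is a rational function of $x_1$, and the final marked point is a rational function of $(x_0, x_1)$ that is nonconstant in $x_0$. If $m - 1$ is sufficiently divisible, then $L_m(x_1)$ is $2$-adically close to $x_1$, so a preliminary move $L_m$ preserves $v(\mu) > 0$. By Merel's theorem \cite{Merel}, torsion points of elliptic curves over quadratic extensions of $k$ have bounded order. The pairs $(x_0, x_1) \in k^2$ for which the marked point becomes weighted or torsion thus lie in a proper closed subset, which some such $L_m$ avoids.
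\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Belyi}]
By Lemmas \ref{lem:Descent} and \ref{lem:Round}, it suffices to treat the configuration in Lemma \ref{lem:Steer}. With $c = 4(\mu^3 - 1)$, one has $R_\mu = c(\tau - \tau_i)^3 + \ell_i^2$ for $i = 0, 1$, where
\[
\tau_0 = 0, \quad \ell_0 = 1 + 3\mu\tau, \qquad \tau_1 = \frac{1}{1-\mu}, \quad \ell_1 = \sqrt{-3}\left((\mu + 2)\tau + \frac{\mu+1}{\mu-1}\right).
\]
Thus the points of $E_\mu$ over $t = 1$ have order $3$. The same holds over $\om$ and $\om^2$, since $R_{\om\mu}(\tau/\om) = R_\mu(\tau)$. The origin lies over $t = \mu$.

For odd $m$ and a point $T$ of order two, $Q \mapsto 3mQ + T$ therefore descends to an admissible map to the $\tau$-line with weight $6$ at the roots of $R_\mu$ and weight $2$ at $\infty$. The image of the marked point takes infinitely many values as $m$ varies. It is then enough to find one admissible map from this weighting to $w_0$.

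The curve $\eta^6 = R_\mu(\tau)$, which belongs to the genus four family in \cite{Moller}, has two equivariant maps to $E$:
\[
\sigma_i = \left(-c^{1/3}(\tau - \tau_i)/\eta^2,\ \ell_i/\eta^3\right).
\]
With $\theta = -c^{1/3} d\tau/\eta^5$, they pull $dX/Y$ back to
\[
(1 + \mu\tau)\,\theta \qquad \text{and} \qquad \tfrac{\sqrt{-3}}{3}\,(1 + (\mu + 2)\tau)\,\theta.
\]
Write $\mu = 2b/d$ with $b, d \in \bbZ[\om]$ and $d$ prime to $2$. Then $\sigma = (b + d)\sigma_0 + b\sqrt{-3}\,\sigma_1$ pulls $dX/Y$ back to $d \cdot \theta$. So $\sigma$ has index $3$ at the three points over $\tau = \infty$ and is \'etale elsewhere.

At each of these three points, $\sigma_0$ and $\sigma_1$ take the same value, a point of order two. As $1 + \sqrt{-3}$ is divisible by $2$, the value of $\sigma$ is $d$ times this point, which again has order two. Hence $\pi \circ \sigma$ descends to a function of $\tau$ that sends $\infty$ to $-1$ with index $3$ and has simple poles at the roots of $R_\mu$. Its other ramification has indices $3, 2, 6$ over $0, -1, \infty$. This map is admissible to $w_0$.
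\end{proof}

Theorem \ref{thm:Belyi} and Lemmas \ref{lem:Pullback} and \ref{lem:Start} give the following.

\begin{cor}\label{cor:Six}
For every finite $A \subset \bbP^1(\Qb)$ there is a pair adapted to $6_A$. Consequently, the function field of any product of two curves over $\Qb$ embeds in $\calF$.
\end{cor}

For the second assertion, choose maps from the two curves to $\bbP^1$ with simple ramification, and let $A$ contain their branch values.

\section{Ramification along smooth fibers}\label{sec:Smooth}

This section strengthens Corollary \ref{cor:Six} by making $x$ take prescribed values to arbitrarily high order. The construction needs one extra factor of two, which comes from the first lemma.

\begin{lem}\label{lem:Twelve}
For every finite $A \subset \bbP^1(\Qb)$ there is a pair $(x,y)$ adapted to $6_A$ such that $12$ divides $(x \cdot c)$ for all $c \in A$.
\end{lem}

\begin{proof}
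By Theorem \ref{thm:Belyi} and Lemma \ref{lem:Pullback}, it suffices to take $A = \{0, 1, \infty\}$. Five points of $\bbP^1(\calF)$ span a metric tree with respect to $\nu$, which is invariant under $\mathrm{PGL}_2(\calF)$. Let $\ell(p,q)$ be the length of the edge separating $p, q$ from the other three points, or $0$ if there is none. For the points $0, 1, \infty, x, y$ and $\{c, c', c''\} = A$,
\begin{gather*}
\min\{(x \cdot c), (y \cdot c)\} = \ell(c', c''), \qquad (x \cdot c) = \ell(c', c'') + \ell(x, c), \\
(x \cdot y) = \ell(x,y) + \ell(0,1) + \ell(0, \infty) + \ell(1, \infty),
\end{gather*}
and similarly for $(y \cdot c)$.

Take a pair $(s,t)$ adapted to weight $6$ at $\infty$ and at four distinct algebraic numbers $c_i$. The functions $s - c_i$ and $s - t$ have even valuations, so $a_i = \sqrt{s - c_i}$ and $b = \sqrt{s - t}$ lie in $\calF$. Move $a_1, a_2, a_3$ to $0, 1, \infty$, and let $x, y$ be the images of $a_4, b$. The cross-ratio $x$ is a nonconstant algebraic function of $s$, since it degenerates at the points over $s = \infty$ where the four signs split evenly. So $x$ and $y$ are algebraically independent. It remains to show that $12 \mid \ell(a_i, a_j)$ and $6 \mid \ell(a_i, b)$.

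First suppose that $\nu(s) \ge 0$. The $a_i$ have distinct reductions, so the only possible nonzero length is some $\ell(a_i, b) = \nu(a_i - b)$. Note that $(a_i - b)(a_i + b) = t - c_i$. If $a_i$ is a unit, the length is $(t \cdot c_i)$. Otherwise the smaller of $\nu(a_i \pm b)$ is $\frac12 \min\{(s \cdot c_i), (t \cdot c_i)\}$ and their sum is $(t \cdot c_i)$. In both cases the length is divisible by $6$.

Now suppose that $\alpha = (s \cdot \infty) > 0$. Put $\gamma = (t \cdot \infty)$ and divide the five points by $a_1$. Each $a_i$ then reduces to $\pm 1$, two with the same reduction have contact $\alpha$, and $\nu(b^2 - a_i^2) = \alpha + \nu(t - c_i)$.

If $\gamma \ge \alpha$, then $12 \mid \alpha$ by (A2), $b$ does not reduce to $\pm 1$, and every nonzero length equals $\alpha$. If $\gamma < \alpha$, then $12 \mid \gamma$. The vertices at depth $\alpha$ in the two classes $\pm 1$ are at distance $2\alpha$. When $\gamma > 0$, $b$ leaves the path joining them at distance $\gamma$ from an end. When $\gamma = 0$, it leaves at that end, or follows one $a_i$ for a further distance $(t \cdot c_i)$. So $\ell(a_i, a_j) \in \{0, \gamma, 2\alpha - \gamma\} \subset 12\bbZ$, and $\ell(a_i, b)$ is such a number plus possibly $(t \cdot c_i)$.
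\end{proof}

\begin{lem}\label{lem:g}
Fix $N \ge 2$. For all but finitely many $\lambda \in \Qb$ there is a nonconstant $g \in \Qb(t)$ with the following properties.
\begin{enumerate}
\item All ramification of $g$ is simple, as are its zeros and poles. The points $0$ and $\infty$ are not zeros, poles, or critical points.
\item At each solution $t_0 \in \bbP^1$ of $g(\lambda t) = \om g(t)$, the function $g$ is finite, $g(\lambda t) - \om g(t)$ vanishes to order $N$, and $g$ is unramified at $\lambda t_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g$ of degree $N$, these conditions on $(\lambda, g)$ are constructible over $\Qb$. It thus suffices to find complex solutions for infinitely many $\lambda$. Let $p = 2$ and $q = 1 + \om$, so that $1 - q = \om(1 - p)$. Choose $a$ with $a^N = pq$, and set
\[
g_0 = \frac{\rho - p}{\rho - q}, \qquad \rho = \left(\frac{t - a}{t - 1}\right)^N.
\]
Then $g_0$ is ramified only at $a$ and $1$, and
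\[
g_0(0) = \om g_0(a) = \om p/q, \qquad g_0(1) = \om g_0(\infty) = 1.
\]

The functions $g$ of degree $N$ near $g_0$ with $g(\infty) = \om^{-1}$ form a manifold of dimension $2N$. Require that
\[
g(\lambda t) - \om g(t) = O\big((t-a)^N\big), \qquad g(t) - \om g(t/\lambda) = O\big((t-1)^N\big).
\]
These are $2N$ equations, holomorphic in $(\lambda, g)$ near $(0, g_0)$. A solution with $\lambda = 0$ is totally ramified at $a$ and $1$, so it equals $(\rho - p')/(\rho - q')$. The equations then say that $1 - q' = \om(1 - p')$ and $p'q' = a^N$, so $g_0$ is an isolated solution. The full solution set has positive dimension at $(0, g_0)$. Hence there are solutions $(\lambda, g) \to (0, g_0)$ with $\lambda \ne 0$.

For such a solution, the two distinct maps $g(\lambda t)$ and $\om g(t)$ agree at $2N$ points counted with multiplicity. These must be $a$ and $1/\lambda$, each with multiplicity exactly $N$.

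All critical points of $g$ are near $a$ or $1$. Differentiate the first equation and use $g_0'(0) \ne 0$. The critical points near $a$ are then the solutions of $(t-a)^{N-1} W(t) = \lambda$, where $W$ converges near $a$ to a nonvanishing holomorphic function. On a fixed small disk the left side has no critical point except possibly $a$, so these solutions are simple and different from $a$. The same argument applies at $1$, because $g_0$ is unramified at $\infty$. In particular $g$ is unramified at $1$ and at $\lambda a$. The remaining conditions are open and hold for $g_0$.
\end{proof}

\begin{prop}\label{prop:Heavy}
Let $A, S \subset \bbP^1(\Qb)$ be finite and disjoint, and let $N \ge 2$. There is a pair $(x,y)$ adapted to $6_A$ such that $N$ divides $(x \cdot s)$ for all $s \in S$.
\end{prop}

\begin{proof}
Let $w_1$ have weights $6, 2, 6$ at $0, 1, \infty$. The main claim is that for each $\lambda \ne 0, 1$ allowed by Lemma \ref{lem:g}, there is a pair $(x', y')$ adapted to $w_1$ with $N \mid (x' \cdot \lambda)$.

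This implies the proposition. The map $1 - t^2$ is admissible to $w_1$ from the weights $3, 6, 6$ at $\infty, 1, -1$. Theorem \ref{thm:Belyi} therefore gives an admissible map $(\bbP^1, 6_A) \to (\bbP^1, w_1)$ sending $S$ to a single allowed $\lambda$. It is unramified on $S$, so Lemma \ref{lem:Pullback} supplies the desired pair.

To prove the claim, take $g$ from Lemma \ref{lem:g}. Give $0, \infty$ weight $6$, and give the zeros and poles of $g$ weight $2$. Then $g^3$ is admissible from this weighting to $6_\Sigma$ for some finite $\Sigma \subset \bbP^1(\Qb)$. Let $(x,y)$ be the pair that Lemma \ref{lem:Twelve} provides for $\Sigma$. By Lemma \ref{lem:Pullback} there are $x_1, x_2, y_1 \in \calF$ with
\[
g(x_1)^3 = x, \qquad g(x_2) = \om g(x_1), \qquad g(y_1)^3 = y.
\]
Both pairs $(x_i, y_1)$ are adapted, and $12 \mid \nu(x_i)$. Set
\[
x' = x_2/x_1, \qquad y' = y_1/x_1.
\]
Since $g(0) \ne \om g(0)$, the function $x'$ is not constant, and so $x', y'$ are algebraically independent.

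Condition (A1) holds at $0$ and $\infty$ because $12 \mid \nu(x')$ and $6 \mid \nu(y')$. For (A2) at these points, the only case to check is when $\nu(y_1)$ lies strictly between $\nu(x_1)$ and $\nu(x_2)$. Then $|\nu(y_1)| = \min\{(x_i \cdot c), (y_1 \cdot c)\}$ for some $i$ and some $c \in \{0, \infty\}$, so it is divisible by $12$. The valuations $\nu(x_i - y_1)$ are even, and hence so are $(y' \cdot 1)$ and $(x' \cdot y')$.

Suppose that $(x' \cdot 1) > 0$. Then $x_1$ and $x_2$ have a common reduction $c$ with $g(c) = \om g(c)$, so $c$ is a zero or pole of $g$. In particular $c \ne 0, \infty$, and $g^{\pm 1}$ is a local coordinate at $c$. It follows that $(x' \cdot 1) = (x_1 \cdot x_2) = (x_1 \cdot c)$, which is even. Furthermore,
\[
\min\{(x' \cdot 1), (y' \cdot 1)\} = \min\{(x_1 \cdot c), (x_1 \cdot y_1)\} = \min\{(x_1 \cdot c), (y_1 \cdot c)\}
\]
is divisible by $4$. Thus $(x', y')$ is adapted to $w_1$.

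Finally, if $(x' \cdot \lambda) > 0$, then $x_1$ reduces to a solution $t_0 \ne 0, \infty$ of $g(\lambda t) = \om g(t)$. As $g$ is finite and unramified at $\lambda t_0$,
\[
(x' \cdot \lambda) = \nu\big(g(x_2) - g(\lambda x_1)\big) = \nu\big(\om g(x_1) - g(\lambda x_1)\big) = N (x_1 \cdot t_0). \qedhere
\]
\end{proof}

\section{Elliptic fibrations}\label{sec:Elliptic}

Fix $n \ge 3$ and an elliptic curve $E_0$ over $\Qb$. For $P \in E_0 \smallsetminus E_0[2]$, consider covers $f : Y \to E_0$ of degree $n$ with monodromy group $S_n$ that have one simple ramification point over each of $\pm P$ and no other ramification. They exist, since the commutator of $(1\,2\, \cdots\, n)$ and $(1\,2)$ is a product of two transpositions, and $Y$ has genus two.

These covers have no automorphisms. They therefore have a fine moduli space, which is finite \'etale over $E_0 \smallsetminus E_0[2]$ and defined over $\Qb$. Let $H$ be a component and $\calY \to H \times E_0$ the universal cover.

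Near a point of $E_0[2]$, use a coordinate in which negation is $Q \mapsto -Q$. Outside a small disk containing $\pm P$, the cover does not depend on $P$. The two transpositions are equal, disjoint, or overlapping. Accordingly, the ramified part over the disk is
\begin{equation}\label{eq:Local}
\text{(i) } z^2 = Q^2 - P^2, \quad \text{(ii) } z_\pm^2 = Q \mp P, \quad \text{(iii) } 4z^3 - 3p^2 z = Q \text{ with } p^3 = P.
\end{equation}
In every case the family is single-valued in $p = P^{1/3}$ and has a limit $Y_0 \to E_0$ at $p = 0$.

\begin{lem}\label{lem:GenusTwo}
Suppose that $(P,Q)$ and $(-P, Q)$ are pairs in $E_0(\calF)$ adapted to weight $3$ on $E_0[2]$. Then $(P,Q)$ lifts to $\calY(\calF)$.
\end{lem}

\begin{proof}
The map $\calY \to E_0 \times E_0$ is finite \'etale away from $2P = 0$ and $Q = \pm P$. By Lemma \ref{lem:Lift}, it suffices to show that every sheet is single-valued on a small punctured disk transverse to $D$. If $P$ does not reduce into $E_0[2]$, this follows because $(Q \cdot \pm P)$ is even.

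Otherwise $p$ is single-valued, since $3 \mid \nu(P)$. The only remaining case is when $Q$ has the same reduction as $P$. The valuations $\nu(Q \mp P)$ are even, which handles (i) and (ii). In case (iii),
\[
z = \tfrac12\left(\rho + p^2/\rho\right), \qquad \rho^3 = Q \pm \sqrt{Q^2 - P^2}.
\]
The two values of $\rho^3$ have valuations $m$ and $2\nu(P) - m$, where $m = \min\{\nu(P), \nu(Q)\}$. Both are divisible by $3$.
\end{proof}

Since $f$ does not factor through a nontrivial isogeny, $f^*$ is injective and $E' = \ker(f_* : \Jac Y \to E_0)$ is an elliptic curve. From $f_* f^* = n$ one obtains the observation of \cite{FK} that
\begin{equation}\label{eq:Level}
E'[n] = f^* E_0[n].
\end{equation}
Let $j : H \to \bbC$ be the $j$-invariant of $E'$. It is defined over $\Qb$.

\begin{lem}\label{lem:Punctures}
The function $j$ is not constant. Given a finite set $J \subset \Qb$, one can choose $E_0$ so that $j$ takes no value in $J$ at a puncture of $H$.
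\end{lem}

\begin{proof}
The Jacobian of $Y$ is a quotient of $E_0 \times E'$ by a group of order $n^2$. An abelian surface has finitely many principal polarizations up to isomorphism, so constant $j$ would force $Y$ to be constant. A fixed $Y$ has finitely many maps of degree $n$ to $E_0$ up to translation, whereas the difference $2P$ of the branch points varies. So $j$ is not constant.

Now consider the limit $Y_0$ at a puncture. In case (i) of \eqref{eq:Local} it has one node, and its normalization is \'etale over $E_0$. If $Y_0$ is irreducible, then $j = \infty$. If it is reducible, then the limit of $E'$ is isogenous to $E_0$.

In cases (ii) and (iii), $Y_0$ is smooth and branched over a single point of $E_0$. As $E_0$ varies, such covers of degree $n$ sweep out finitely many Teichm\"uller curves in genus two. The Jacobian along a Teichm\"uller curve in genus two has no constant elliptic factor, by the main theorem of \cite{Moller} or because its second Lyapunov exponent is $1/3$ or $1/2$ \cite{Bainbridge}. Thus these limits have $j \in J$ for only finitely many $E_0$. It suffices to avoid those and finitely many isogeny classes.
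\end{proof}

\begin{prop}\label{prop:Elliptic}
If $V \to C$ is a genus one fibration defined over $\Qb$, then $\bbC(V)$ embeds in $\calF$.
\end{prop}

\begin{proof}
A base change of $V$ dominates $V$, so assume that the generic fiber is an elliptic curve with rational $3$-torsion. If its $j$-map $j_V : C \to \bbP^1$ is constant, then a further base change is birational to a product and Corollary \ref{cor:Six} applies.

Otherwise, let $J$ be the set of finite branch values of $j_V$. Let $n$ be a common multiple of $3$ and all ramification indices of $j_V$, including those at poles. Choose $E_0$ by Lemma \ref{lem:Punctures}. Let $A$ be the branch set of $E_0 \to E_0/{\pm 1} = \bbP^1$, and let $S$ be the image in $\bbP^1$ of the finite set $j^{-1}(J) \subset H$. Then $S$ is algebraic and disjoint from $A$.

Take $(x,y)$ from Proposition \ref{prop:Heavy} with $N = n$. By Lemmas \ref{lem:Pullback} and \ref{lem:GenusTwo}, it lifts first to $(P,Q)$ and then to $\calY(\calF)$. This gives a point $h \in H(\calF)$, a cover $f : Y \to E_0$ over $\calF$, and a point $R \in Y(\calF)$ with $f(R) = Q$.

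The key point is that $n$ divides $(j(h) \cdot c)$ for every $c \in J \cup \{\infty\}$. For $c = \infty$, \eqref{eq:Level} shows that $j(h)$ lifts to the modular curve of full level $n$, all of whose cusps have width $n$. If $j(h)$ reduces to $c \in J$, then by the choice of $E_0$ the point $h$ reduces to a point of $H$ over some $s \in S$. The map $H \to \bbP^1$ is \'etale there, so $(j(h) \cdot c)$ is a multiple of $(x \cdot s)$, and hence of $n$.

By Lemma \ref{lem:Lift}, $j(h) = j_V(a)$ for some nonconstant $a \in C(\calF)$. The fiber $V_a$ and $E'$ are elliptic curves over $\calF$ with the same nonconstant $j$-invariant, so they are quadratic twists of one another. Both have rational $3$-torsion, so they are isomorphic.

Finally, consider the point
\[
(n - f^* f_*)(2R - K_Y) \in E'(\calF).
\]
This formula defines a nonconstant map $Y \to E'$, and $R$ is transcendental over $\bbC(x)$. Hence this point is transcendental over $\bbC(x)$, while $a$ is algebraic over $\bbC(x)$. The corresponding $\calF$-point of $V$ is therefore generic.
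\end{proof}

\section{Remaining cases for Theorem \ref{thm:Main}}\label{sec:Cleanup}

The necessity of a model over $\Qb$ comes from the following lemma.

\begin{lem}\label{lem:Necessary}
Let $W$ be a smooth complex projective curve or surface with $\kappa(W) \ge 0$. If $W$ is dominated by a variety $X$ defined over $\Qb$, then $W$ is birational to a variety defined over $\Qb$.
\end{lem}

\begin{proof}
After resolving and cutting by general hypersurfaces over $\Qb$, assume that $X$ is smooth and projective with $\dim X = \dim W$. Spread $W$ out to a fibration $\phi : \calW \to B$ of smooth projective varieties over $\Qb$, with a dominant map $X \times B \dashrightarrow \calW$ over $B$. Then $W$ is the fiber over a point $b \in B(\bbC)$ that is generic over $\Qb$.

Pulling back pluricanonical forms embeds $\phi_* \mathcal{O}(mK_{\calW/B})$ in the trivial bundle with fiber $H^0(X, mK_X)$. Its determinant thus has Iitaka dimension at most zero for every $m$. Kawamata proved that, when the geometric generic fiber has a good minimal model, this Iitaka dimension is at least the variation of the family for some $m$ \cite[Thm.\ 1.1]{Kawamata}.

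So the variation is zero, and the fibers over a dense open subset of $B(\bbC)$ are mutually birational. That subset contains both a $\Qb$-point and an $\Aut(\bbC/\Qb)$-conjugate of $b$. Conjugating back proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Clearly (1) implies (2). A ball quotient of dimension at least two has a finite cover defined over $\Qb$; see \cite[\S 8]{BU}, which includes nonarithmetic lattices. Thus (2) implies (3) by Lemma \ref{lem:Necessary}, applied to $V$ when $\kappa(V) \ge 0$ and to the base of the ruling when $V$ is ruled and irrational. Rational surfaces satisfy (3) trivially.

Now assume that $V$ is defined over $\Qb$, and use the classification of surfaces \cite{Beauville}. A ruled surface is birational to a product of curves. An abelian surface is isogenous to a Jacobian or to a product of elliptic curves, so it is dominated by a product of curves. Corollary \ref{cor:Six} covers these cases. Enriques surfaces, bielliptic surfaces, and surfaces with $\kappa = 1$ have genus one fibrations, so Proposition \ref{prop:Elliptic} applies.

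Every complex projective K3 surface is swept out by a one-parameter family of curves of geometric genus one. This goes back to Bogomolov and Mumford; see \cite{CG}. Thus it is dominated by a genus one fibration, which can be taken over $\Qb$ by specialization. Proposition \ref{prop:Elliptic} again gives (1).
\end{proof}

\begin{rem}
The method also reaches some surfaces of general type. For any curve $C$ over $\Qb$, Corollary \ref{cor:Six} and Lemma \ref{lem:Pullback} give algebraically independent $x, y \in C(\calF)$ with $(x \cdot y)$ even. By Lemma \ref{lem:Lift}, condition (1) of Theorem \ref{thm:Main} then holds for every cover of $C \times C$ that is branched only over the diagonal, with indices at most two.
\end{rem}

\section{Compact quotients}\label{sec:Compact}

\begin{proof}[Proof of Theorem \ref{thm:Compact}]
The Deligne--Mostow lattice with weights $(3,3,5,5,8)/12$ is cocompact and arithmetic \cite{DM}. Put the last three points at $0, \infty, 1$. The quotient is the blowup of $\bbP^1 \times \bbP^1$ at $(1,1)$. It has branching order $3$ where a coordinate is $0$ or $\infty$, order $12$ where a coordinate is $1$, and order $6$ on the exceptional curve.

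Thus the two coordinates satisfy (A1) for the weights $3, 3, 6$ at $0, \infty, 1$. The map $t^3$ is admissible to this weighting from weight $6$ on the cube roots of unity. Only (A1) is needed to lift the coordinates through admissible maps. The argument for Corollary \ref{cor:Six} therefore shows that finite covers of this quotient dominate every product of two curves over $\Qb$.

A surface dominated by a product of curves can be specialized to $\Qb$ together with that product. It thus suffices to find a projective surface dominated by a product in each deformation class of minimal surfaces with $\kappa \le 1$. Ruled, abelian, and bielliptic surfaces are all dominated by products. K3 surfaces deform to the Kummer surface of a product of elliptic curves, and Enriques surfaces deform to a quotient of one \cite[\S V.23, Ch.\ VIII]{BHPV}.

Let $V \to C$ be minimal with $\kappa(V) = 1$, Euler number $12d$, and multiple fibers of multiplicities $m_1, \dots, m_r$. If $d = 0$, then the $j$-map is constant and $V$ is dominated by a product. If $d > 0$, then the deformation class is determined by $d$, the genus of $C$, and the $m_i$ \cite[Thm.\ I.7.6]{FM}.

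In the latter case, choose translations of $E$ of orders $m_1, \dots, m_r$ and $2d$ involutions $Q \mapsto a - Q$ with $a$ torsion, the last one chosen so that the product of all these maps is the identity. They generate a finite group $G$, and they are the local monodromies of a $G$-cover $C' \to C$. The relatively minimal model of $(C' \times E)/G \to C$ has $2d$ fibers of type $\mathrm{I}_0^*$, multiple fibers of multiplicities $m_i$ with smooth reduction, and no other singular fibers. It is therefore deformation equivalent to $V$, and it is dominated by $C' \times E$.
\end{proof}

\end{document}
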